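\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\torus}{\mathbb{T}}
\newcommand{\spinc}{\mathfrak{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hm}{\overline{HM}}
\newcommand{\loc}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Heegaard Floer Homology and Cup Homology at a Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotically sharp range of first Betti numbers in which $HF^\infty(Y,\spinc)$, for $\spinc$ torsion, agrees with Mark's cup homology at a prime $p$. The two are isomorphic over $\Z_{(p)}$ whenever $b_1(Y)\leq 4p-2$. With mod $p$ coefficients, the smallest first Betti number at which they differ lies between $4p+\sqrt{2p}-3$ and $4p+4\sqrt{6p}+15$ for all $p>128$.
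\end{abstract}

\section{Introduction}

Heegaard Floer homology assigns several modules to a closed, connected, oriented three-manifold $Y$ with a Spin$^c$ structure $\spinc$. The simplest is $HF^\infty(Y,\spinc)$. When $\spinc$ is torsion, it determines $HF^+$ and $HF^-$ in all but finitely many degrees, and it depends only on the triple cup product form $\mu_Y$ on $H^1(Y;\Z)$.

Ozsv\'ath and Szab\'o construct a spectral sequence from $\Lambda^*H^1(Y;\Z)\otimes\Z[U,U^{-1}]$ to $HF^\infty(Y,\spinc)$ in \cite{hfpa}. Conjecture 4.10 of \cite{plumbed} predicts that its only differential is contraction with $\mu_Y$. The homology of this contraction is Mark's cup homology $HC^\infty(Y)$ \cite{mark}. For a coefficient ring $R$, we are thus led to ask whether
\begin{equation}\label{iso}\tag{$*$}
HF^\infty(Y,\spinc;R)\cong HC^\infty(Y;R)
\end{equation}
as relatively graded $R[U,U^{-1}]$-modules.

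For $R=\Q$ this follows from work of Kronheimer and Mrowka \cite{km} and the isomorphism with monopole Floer homology \cite{klt}. For $R=\F_2$, Lidman treats $b_1\leq4$ in \cite{lidmancmh} and states \eqref{iso} for all $Y$ in \cite{lidman}. Lin and Miller Eismeier \cite{lme} compute $HF^\infty(Y,\spinc;\Z)$ by adding higher terms to the differential of cup homology. They ask whether \eqref{iso} holds over $\Z$, having found no exception among random forms with $b_1\leq12$. Faulkner Valiente and Miller Eismeier \cite{fvme} conjecture that it does, and prove it for $\Sigma_g\times S^1$ using the calculation of Jabuka and Mark \cite{jm}.

In this paper we determine how far \eqref{iso} holds at each prime.

\begin{theorem}\label{main}
Let $p$ be a prime, and let $\spinc$ denote any torsion Spin$^c$ structure.
\begin{enumerate}
\item If $b_1(Y)\leq4p-2$, then \eqref{iso} holds over $\Z_{(p)}$, and hence over $\F_p$.
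\item If $p>128$ and $b_1(Y)\leq4p+\sqrt{2p}-3$, then \eqref{iso} holds over $\F_p$.
\item There is a manifold $Y$ with $b_1(Y)\leq4p+4\sqrt{6p}+15$ for which the rank of $HF^\infty(Y,\spinc;\F_p)$ is strictly less than that of $HC^\infty(Y;\F_p)$.
\end{enumerate}
\end{theorem}

Let $\beta(p)$ be the least first Betti number for which \eqref{iso} fails over $\F_p$. Connected sums with $S^1\times S^2$ give failures at every larger Betti number. Theorem~\ref{main} says that $\beta(p)-4p$ has order of magnitude exactly $\sqrt p$. It also has a consequence which involves all primes at once.

\begin{corollary}\label{invert}
Let $N=\lfloor(b_1(Y)+1)/4\rfloor$. Then \eqref{iso} holds over $\Z[1/N!]$. In particular, it holds over $\Z$ if $b_1(Y)\leq6$. The denominator $4$ cannot be replaced by any larger constant.
\end{corollary}

At the prime $2$ we can say somewhat more.

\begin{theorem}\label{modtwo}
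The isomorphism \eqref{iso} holds over $\F_2$ if $b_1(Y)\leq10$. It fails for a manifold with $b_1(Y)=16$.
\end{theorem}

\begin{remark}
Thus Theorem 1.1 of \cite{lidman} needs a restriction on $b_1$. The difficulty appears to be Lemma 9.3 of that paper, which identifies a map in the surgery complex with $Id+(d_3^{K})_*$. The argument there controls only the leading terms with respect to a filtration. For $\Sigma_g\times S^1$ the corresponding map is an exponential \cite{jm}. We use no results from \cite{lidman}.
\end{remark}

The proof begins by putting the complex for $HF^\infty$ in closed form. At the prime $p$, the first obstruction to \eqref{iso} is then a single form $\xi$ of degree $2p+1$, built from the $p$th divided powers of the contractions of $\mu_Y$. It is harmless unless one of these contractions has rank at least $4p-2$, which gives part (1). The same numerical phenomenon produces $p$-torsion for $\Sigma_g\times S^1$ exactly when $g\geq2p-1$ \cite{fvme}. For part (2), we show that slightly beyond this range a nontrivial obstruction forces $\mu_Y$ to agree with the form of $\Sigma_g\times S^1$ outside a small subspace, and that such forms are unobstructed after all. For part (3), we detect the obstruction by adding only $O(\sqrt p)$ variables to the form of $\Sigma_{2p-1}\times S^1$.

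\begin{remark}
These results do not give the exact value of $\beta(p)$, or the best constant in front of $\sqrt p$. Over $\Z_{(p)}$, they show that the first failure occurs at $4p+O(\sqrt p)$, but not that the second term is necessary.
\end{remark}

\section{The Twisted Complex}\label{model}

\subsection{Notation and Review}

Choose a basis of $H^1(Y;\Z)$, let $e_1,\ldots,e_n$ be the dual basis, and let $\Lambda$ be the exterior algebra on the $e_i$. We regard $\mu=\mu_Y$ as an element of $\Lambda^3$. Write $\partial_i$ for the odd derivation with $\partial_ie_j=\delta_{ij}$, and put $\mu_i=\partial_i\mu$. Then $\sum e_i\mu_i=3\mu$.

For $\eta\in\Lambda^2$, the divided power $\gamma_k(\eta)=\eta^k/k!$ is defined over $\Z$, and so over any ring. If $\eta$ is written as a sum of products of two linear forms, then $\gamma_k(\eta)$ is the $k$th elementary symmetric function of the summands. We have
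\[
\gamma_k(\eta+\eta')=\sum_j\gamma_j(\eta)\gamma_{k-j}(\eta'),\qquad k\gamma_k(\eta)=\eta\,\gamma_{k-1}(\eta).
\]

Let $\torus=H^1(Y;\mathbb{R})/H^1(Y;\Z)$, so that $H^*(\torus;\Z)=\Lambda$, and let $T$ be a variable of degree $-2$. We need two results from Floer theory. One is the isomorphism $HF^\infty(Y,\spinc;\Z)\cong\hm_*(Y,\spinc;\Z)$ of relatively graded groups, for torsion $\spinc$ \cite{klt}. The other is the following; see also the introduction of \cite{lme}.

\begin{theorem}[Kronheimer--Mrowka, Sections 34.3 and 35.1 of \cite{km}]\label{kmmodel}
Let $\spinc$ be torsion. There are simplicial structures on $\torus$ and $S^3$, a simplicial map $\zeta:\torus\to S^3$, and a cocycle $\tau$ generating $H^3(S^3;\Z)$ with $[\zeta^*\tau]=\mu$, such that $\hm^*(Y,\spinc)$ is the cohomology of
\begin{equation}\label{twisted}
\big(C^*(\torus)[T],\ d+T\zeta^*\tau\smile\big)
\end{equation}
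after $T$ is inverted.
\end{theorem}

\subsection{A Closed Formula}

\begin{proposition}\label{closed}
The complex \eqref{twisted} is homotopy equivalent over $\Z[T]$ to $\Lambda[T]$ with differential given by multiplication by
\[
\Theta=T\mu+\sum_{k\geq2}T^k\sum_{i=1}^ne_i\,\gamma_k(\mu_i).
\]
Modulo $T$, the equivalence induces the identity of $H^*(\torus)=\Lambda$.
\end{proposition}

This is a variant of the main theorem of \cite{lme}. We follow the strategy of that paper, which is to transfer the differential to $\Lambda$ and then identify it rationally. Since we need this particular formula, we give a proof.

Let $R$ be $\Z$ or $\Q$ and let $S=R[[s_1,\ldots,s_n]]$. Let $K=S\otimes\Lambda$ be the Koszul complex, whose differential is multiplication by $\kappa=\sum s_ie_i$. Given $\theta=\sum_{k\geq1}T^k\theta_k$ with $\theta_k\in\Lambda^{2k+1}\otimes R$, write $K_\theta=(K[T],\kappa+\theta)$. Every complex below has the form $C[T]$ with $C$ bounded. The $T$-adic filtration is therefore finite in each degree, and a quasi-isomorphism modulo $T$ is a quasi-isomorphism.

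\begin{lemma}\label{rigid}
If $K[T]$ is given an $S[T]$-linear differential of degree one which is congruent to $\kappa$ modulo $T$, then it is isomorphic to some $K_\theta$ by a map congruent to the identity. If $K_\theta$ and $K_{\theta'}$ are homotopy equivalent over $S[T]$, then $\theta=\theta'$.
\end{lemma}

\begin{proof}
Up to a shift, $K$ is a free resolution of $R$. Hence $\operatorname{End}_S(K)\to\operatorname{Hom}_S(K,R)$ is a quasi-isomorphism, and it follows that the inclusion $\Lambda\otimes R\to\operatorname{End}_S(K)$ by left multiplication is one too.

Suppose the differential is $\kappa+\theta+T^k\delta$ modulo $T^{k+1}$. Since it squares to zero, $\delta$ is a cocycle in $\operatorname{End}_S(K)$. So $\delta=\lambda+[\kappa,h]$ with $\lambda\in\Lambda^{2k+1}\otimes R$. Conjugation by $1+T^kh$ removes $[\kappa,h]$, and the first claim follows by induction on $k$.

For the second claim, $\operatorname{Hom}_{S[T]}(K_\theta,K_{\theta'})$ contains $(\Lambda\otimes R)[T]$, with differential $\theta'-\theta$, as a quasi-isomorphic subcomplex. An equivalence is thus homotopic to multiplication by an element $\lambda$ of degree zero with $(\theta'-\theta)\lambda=0$. The constant term of $\lambda$ must be a unit, so $\lambda$ is invertible.
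\end{proof}

\begin{proof}[Proof of Proposition~\ref{closed}]
\emph{Step 1: transfer.} Take $R=\Z$, and let $\loc$ be the rank one local system of $S$-modules on $\torus$ with monodromies $1+s_i$. Let $M$ be the complex \eqref{twisted} with coefficients in $\loc$. The cochain complex of $\loc$ for the product cell structure on $\torus$ is $K$. By the homological perturbation lemma and Lemma~\ref{rigid}, $M$ is homotopy equivalent to $K_\theta$ for some integral $\theta$. Setting all $s_i=0$, we see that \eqref{twisted} is equivalent to $(\Lambda[T],\theta)$, compatibly with $H^*(\torus)=\Lambda$.

\emph{Step 2: the rational model.} Now take $R=\Q$ and put $t_i=\log(1+s_i)$. Let $A$ denote polynomial differential forms. There are natural quasi-isomorphisms of differential graded algebras $C^*(X)\to B(X)\leftarrow A(X)$ for simplicial sets $X$, where $B=C_{PL}\otimes A_{PL}$ (Section 10 of \cite{fht}). Each of the three functors gives a complex with coefficients in $\loc$, consisting of the equivariant power series in the $s_i$ with coefficients on the universal cover of $\torus$. These complexes are modules over the corresponding algebras of $S^3$. Filtering by powers of $(s_1,\ldots,s_n)$ shows that the comparison maps remain quasi-isomorphisms.

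Let $\nu\in A^3(S^3)$ represent $[\tau]$. Both $\tau$ and $\nu$ square to zero. The operators $d+T\tau$ and $d+T\nu$ are conjugate by an element of $1+TB(S^3)[T]$. Indeed, arguing as in Lemma~\ref{rigid}, the first obstruction is $[\tau]-[\nu]$ and the others lie in $H^{2k+1}(S^3)=0$ for $k\geq2$. Thus $M$ is quasi-isomorphic to $(A(\torus;\loc)[T],\,d+T\zeta^*\nu)$.

Represent each $e_i$ by a closed form, which embeds $\Lambda$ in $A(\torus)$. On the universal cover write $e_i=dh_i$. The section $\exp(\sum t_ih_i)$ trivializes $\loc$ and turns $d$ into $d+\sum t_ie_i$. Also $\zeta^*\nu=\mu+d\alpha$ for some $\alpha$, and conjugation by $\exp(T\alpha)$ removes $d\alpha$. The resulting complex has the quasi-isomorphic subcomplex
\[
(K[T],G),\qquad G=\sum t_ie_i+T\mu.
\]

\emph{Step 3: identifying $\theta$.} There is an $S[T]$-algebra automorphism of $K[T]$ taking $G$ to an element of the form $\kappa+\theta'$. To find it, first substitute $(s_i/t_i)e_i$ for $e_i$. Then, for $k=1,2,\ldots$, write the coefficient of $T^k$ as $\theta'_k+\sum s_ib_i$ with $\theta'_k\in\Lambda\otimes\Q$, and substitute $e_i-T^kb_i$ for $e_i$. The complexes $K_\theta$ and $K_{\theta'}$ are quasi-isomorphic and semifree over $S[T]$, so they are homotopy equivalent. By Lemma~\ref{rigid}, $\theta'=\theta$.

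Let $\psi_i$ be the image of $e_i$ under the inverse automorphism. Then
\begin{equation}\label{generating}
\sum t_ie_i+T\mu=\sum s_i\psi_i+\theta(\psi).
\end{equation}
Put $c_i=s_i+(\partial_i\theta)(\psi)$. Differentiating \eqref{generating} with respect to $e_j$ and to $s_j$ gives
\[
t_j+T\mu_j=\sum_i(\partial_j\psi_i)c_i,\qquad \exp(-t_j)e_j=\psi_j+\sum_i\frac{\partial\psi_i}{\partial s_j}c_i.
\]
Now substitute the nilpotent element $-T\mu_j$ for each $t_j$. The matrix $(\partial_j\psi_i)$ is invertible, so each $c_i$ becomes zero. Hence $\psi_j$ becomes
\[
\sigma(e_j):=e_j\exp(T\mu_j).
\]
This formula defines an automorphism $\sigma$ of the \emph{integral} algebra $\Lambda[T]$, congruent to the identity modulo $T$. Equation \eqref{generating} becomes
\[
-2T\mu=\sum_ie_i\big(1-\exp(T\mu_i)\big)+\sigma(\theta),
\]
which says that $\sigma(\theta)=\Theta$.
\end{proof}

From now on we set $T=1$ and remember only the parity of the grading; after $T$ is inverted this loses nothing. Mark's complex is dual to $(\Lambda,\mu)$. By the universal coefficient theorem, \eqref{iso} holds over $R=\Z_{(p)}$ or $\F_p$ if some parity-preserving automorphism of $\Lambda\otimes R$ takes $\Theta$ to $\mu$. Over $\F_p$, the ranks of the two sides of \eqref{iso} are $\dim H(\Lambda,\Theta)$ and $\dim H(\Lambda,\mu)$.

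\section{The First Obstruction}

In this section $\Lambda$ has coefficients in $\Z_{(p)}$ or $\F_p$. Let $\m=\Lambda^{\geq1}$, and define
\[
J=(\mu_1,\ldots,\mu_n),\qquad \xi=\sum_ie_i\gamma_p(\mu_i)\in\Lambda^{2p+1}.
\]
We begin with an exterior version of Tougeron's finite determinacy argument \cite{tougeron}.

\begin{lemma}\label{determinacy}
Let $I\subset\m^3$ be a homogeneous ideal with $\m I^2\subset JI$. For each odd $\epsilon\in JI$, there are odd $b_i\in I$ such that the automorphism $e_i\mapsto e_i+b_i$ takes $\mu$ to $\mu+\epsilon$.
\end{lemma}

\begin{proof}
For odd $b_i\in I$ we have $\mu(e+b)=\mu+\sum b_i\mu_i+Q(b)$, where $Q(b)\in\m I^2$ collects the terms containing at least two of the $b_i$. So the error $\mu+\epsilon-\mu(e+b)$ always lies in $JI$. If it lies in $\m^N$, we can write it as $\sum c_i\mu_i$ with odd $c_i\in I\cap\m^{N-2}$. After we replace $b$ by $b+c$, the error is $Q(b)-Q(b+c)\in\m^{N+2}$. Start with $b=0$ and iterate.
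\end{proof}

\begin{proposition}\label{normal}
There is a parity-preserving automorphism of $\Lambda$ taking $\Theta$ to an element of $\mu+\xi+\m^{2p+3}$. There is one taking $\Theta$ to $\mu$ if either
\begin{enumerate}
\item[(a)] $\gamma_k(\mu_i)=0$ for all $i$ and all $k\geq p$, or
\item[(b)] $\xi\in J$ and $\m^{4p-1}\subset J$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Theta=\mu+\epsilon+\rho$, where $\epsilon$ consists of the terms with $2\leq k<p$ and $\rho$ of those with $k\geq p$. Then $\epsilon\in\m J^2$. Lemma~\ref{determinacy}, with $I=\m J$, gives an automorphism $\varphi$ with $\varphi(\mu)=\mu+\epsilon$. Thus $\varphi^{-1}(\Theta)=\mu+\varphi^{-1}(\rho)$. This proves the first claim and case (a).

In case (b), take $I=\m J+\m^{2p-1}$. Since $\m^{4p-1}=J\m^{4p-3}\subset JI$, we have $\m I^2\subset JI+\m^{4p-1}=JI$. Next, $\rho\in J$. Indeed, its term with $k=p$ is $\xi$; for $p<k<2p$ we have $\gamma_k(\mu_i)=\mu_i\gamma_{k-1}(\mu_i)/k$; and the remaining terms lie in $\m^{4p-1}$. For degree reasons $\rho\in J\m^{2p-1}$. So $\epsilon+\rho\in JI$, and Lemma~\ref{determinacy} applies.
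\end{proof}

\begin{lemma}\label{smallgenus}
If $\omega\in\Lambda^2$ is a sum of at most $2p-2$ products of two linear forms, then $\gamma_p(\omega)\in(\omega)$.
\end{lemma}

\begin{proof}
Write $\omega=\eta'-\eta$, where $\eta$ and $\eta'$ each have at most $p-1$ summands. Then $\gamma_p(\eta)=\gamma_p(\eta')=0$, so
\[
0=\gamma_p(\omega+\eta)=\gamma_p(\omega)+\sum_{0<j<p}\gamma_j(\omega)\gamma_{p-j}(\eta).
\]
Every term of the last sum is a multiple of $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $n\leq4p-2$. Each $\mu_i$ involves at most $4p-3$ variables. By the normal form for alternating forms over a principal ideal domain, it is a sum of at most $2p-2$ products. Hence $\xi\in J$ by Lemma~\ref{smallgenus}. Since $\m^{4p-1}=0$, Proposition~\ref{normal}(b) applies.
\end{proof}

\section{Going Beyond $4p-2$}

For the rest of the paper the coefficients are $\F_p$. Put $V=\Lambda^1$, and write $\iota_v$ for contraction with $v\in V^*$. Every $\omega\in\Lambda^2$ can be written as $\sum_{k=1}^ga_kb_k$ with the $a_k,b_k$ linearly independent. We call $g$ the \emph{genus} of $\omega$ and the span of the $a_k,b_k$ its \emph{support}. Note that $\omega^p=0$.

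\begin{lemma}\label{lefschetz}
Let $\omega$ have genus $g$, and let $j<g$. Multiplication by $\omega$ is injective on $\Lambda^j$ if $j<2p-2$. Its kernel on $\Lambda^j$ is $\omega^{p-1}\Lambda^{j-2p+2}$ if $j=2p-2$ or $2p-1$.
\end{lemma}

\begin{proof}
We use a theorem of Wilson \cite{wilson}. For $m\geq2i+1$, the inclusion matrix of $i$-subsets against $(i+1)$-subsets of an $m$-set has an integral diagonal form with entries $i+1-h$, for $0\leq h\leq i$, of multiplicity $\binom mh-\binom m{h-1}$.

Extend the $a_k,b_k$ to a basis of $V$. Each monomial is a product of $i$ complete pairs $a_kb_k$ and a monomial $N$ containing no complete pair. For fixed $N$, multiplication by $\omega$ is the above inclusion matrix, where $m$ is the number of pairs disjoint from $N$. In degree $j$ we have $2i+(g-m)\leq j<g$, so $m\geq2i+1$. Modulo $p$, this block is injective if $i<p-1$. If $i=p-1$, its kernel is one-dimensional, and so is spanned by $N\omega^{p-1}$.
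\end{proof}

The goal of this section is the following.

\begin{proposition}\label{beyond}
Let $n=4p-2+d$, where $d\geq1$, $8d\leq p$ and $d(2d+1)\leq4p-3$. Then $\xi\in J$ for every $\mu\in\Lambda^3$.
\end{proposition}

We first see how it is used.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
By part (1) we may assume that $n=4p-2+d$ with $1\leq d\leq\sqrt{2p}-1$. Since $p>128$, Proposition~\ref{beyond} applies and $\xi\in J$. If every $\mu_i$ has genus less than $p$, use Proposition~\ref{normal}(a). Otherwise, by Lemma~\ref{lefschetz}, multiplication by some $\mu_i$ is injective on $\Lambda^j$ for all $j<p$. Dually, it maps onto $\Lambda^{n-j}$. So $\m^{n-p+1}\subset J$. As $n-p+1\leq4p-1$, Proposition~\ref{normal}(b) applies.
\end{proof}

We keep the assumptions on $n$ and $d$ from Proposition~\ref{beyond}. The next two lemmas show that if $\xi\notin J$, then all contractions of $\mu$ are nearly proportional.

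\begin{lemma}\label{operator}
If $\xi\notin J$, then one of the forms $\mu_i$, say $\omega$, has genus at least $2p-1$ and satisfies
\[
(\iota_v\mu)^{d+1}\omega^{p-1}=0\qquad\text{for all }v\in V^*.
\]
\end{lemma}

\begin{proof}
The pairings $\Lambda^j\times\Lambda^{n-j}\to\Lambda^n$ are perfect, so there is $u_0\in\Lambda^{n-2p-1}$ with $Ju_0=0$ and $\xi u_0\neq0$. Choose $i$ with $e_i\gamma_p(\mu_i)u_0\neq0$, and put $\omega=\mu_i$ and $u=e_iu_0$. Then $Ju=0$, while $\gamma_p(\omega)u$ is a nonzero element of $\Lambda^n$. By Lemma~\ref{smallgenus}, $\omega=\sum a_kb_k$ has genus $g=2p-1+s$ with $s\geq0$.

Let $W$ be the support of $\omega$, and extend the $a_k,b_k$ to a basis of $V$ by $n-2g=d-2s$ further variables. Let $\partial$ be the product of the derivatives in these further variables, and put $w=\partial u\in\Lambda^{2g-2p}W$. Then $\omega w=0$, and $\gamma_p(\omega)w$ is a nonzero element of $\Lambda^{2g}W$.

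Consider $F=\sum_k\partial_{b_k}\partial_{a_k}$. On $\Lambda^jW$ we have the identities, valid over $\Z$,
\[
[F,\omega]=g-j,\qquad [F,\gamma_p(\omega)]=(g-j-p+1)\gamma_{p-1}(\omega).
\]
Since $g-\deg w=1-s$, the first identity gives
\[
\omega F^rw=r(s-r)F^{r-1}w.
\]
In particular $\omega F^sw=0$, and $\omega^{r+1}F^rw=0$ for all $r$. As $s<p$, it follows that $\gamma_{p-1}(\omega)F^rw=0$ for $r<s$. The second identity now gives
\[
\gamma_p(\omega)F^sw=F^s\gamma_p(\omega)w.
\]
The right side is a nonzero multiple of $s!\,\gamma_{g-s}(\omega)\neq0$. Thus $F^sw$ is a nonzero element of degree $2p-2$ killed by $\omega$. By Lemma~\ref{lefschetz}, it is a multiple of $\omega^{p-1}$.

We have shown that $\omega^{p-1}=Du$, where $D$ is a multiple of $F^s\partial$. So $D$ is a linear combination of products of $d$ derivatives. Let $\eta=\iota_v\mu$. The commutator of $\eta$ with a derivative is a multiplication operator, which commutes with $\eta$. Hence $\operatorname{ad}_\eta^{d+1}D=0$. Since $\eta u=0$,
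\[
\eta^{d+1}\omega^{p-1}=\eta^{d+1}Du=(\operatorname{ad}_\eta^{d+1}D)u=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{proportional}
Suppose $\omega$ has genus at least $2p-1$ and $\eta\in\Lambda^2$ satisfies $\eta^{d+1}\omega^{p-1}=0$. Then $\eta-c\omega$ has genus at most $d$ for some $c\in\F_p$.
\end{lemma}

\begin{proof}
Regard two-forms as alternating pairings on $V^*$. Restriction to a subspace of codimension $r$ lowers the genus by at most $r$.

Let $P\subset V^*$ be maximal among the subspaces on which $\omega$ vanishes and $\eta$ is nondegenerate. We claim that $\dim P\leq2d$. If not, there is such a subspace $P_0$ of dimension $2d+2$. Since $2d+2\leq p$, the $\omega$-orthogonal of $P_0$ contains a subspace $P_1$ of dimension $2p-2$ on which $\omega$ is nondegenerate. Then $\eta^{d+1}\omega^{p-1}$ is nonzero on $P_0\oplus P_1$, a contradiction.

Let $N$ be the space of vectors orthogonal to $P$ under both forms. It has codimension at most $4d$. If $v,v'\in N$ and $\omega(v,v')=0$, then $\eta(v,v')=0$, since otherwise we could enlarge $P$ by $v$ and $v'$. So the two linear maps $N\to N^*$ satisfy $\eta(v)\in\F_p\,\omega(v)$ for every $v$. This implies $\eta|_N=c\,\omega|_N$ for a constant $c$.

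Put $\eta'=\eta-c\omega$. It vanishes on $N$, so its radical has codimension at most $8d\leq p$. The radical therefore contains a subspace $P_1$ of dimension $2p-2$ on which $\omega$ is nondegenerate. If $\eta'$ were nondegenerate on some subspace $P_0$ of dimension $2d+2$, then $(\eta')^{d+1}\omega^{p-1}$ would be nonzero on $P_0\oplus P_1$. But this product equals $\eta^{d+1}\omega^{p-1}=0$, because $\omega^p=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{beyond}]
Suppose $\xi\notin J$, and take $\omega=\iota_{v_0}\mu$ from Lemma~\ref{operator}. By Lemma~\ref{proportional}, for each $v\in V^*$ we can write
\[
\iota_v\mu=x(v)\omega+\eta_v,
\]
where $\eta_v$ has genus at most $d$. Since $\omega$ has genus greater than $3d$, the scalar $x(v)$ is unique and linear in $v$. So $x=\sum x_ie_i$ is an element of $V$, with $x(v_0)=1$. We have $\gamma_p(\eta_v)=0$ and $x_i^p=x_i$, so $\gamma_p(\mu_i)\equiv x_i\gamma_p(\omega)$ modulo $(\omega)$. Therefore
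\begin{equation}\label{reduced}
\xi\equiv x\,\gamma_p(\omega)\pmod J.
\end{equation}

Put $\mu'=\mu-x\omega$. Both $\mu'$ and $\omega$ are killed by $\iota_{v_0}$, so they lie in the exterior algebra on $\ker v_0$, which is a complement to $x$ in $V$. Since $\eta_v=\iota_v\mu'-x\,\iota_v\omega$, the form $\iota_v\mu'$ is obtained from $\eta_v$ by setting $x=0$. Hence every contraction of $\mu'$ has genus at most $d$.

We next show that $\mu'$ involves few variables, by the argument of Flanders for spaces of matrices of bounded rank \cite{flanders}. Let $\eta$ be a contraction of $\mu'$ of maximal genus $t\leq d$, and let $L$ be its support. For any other contraction $\eta'$, we have $(\eta+\lambda\eta')^{t+1}=0$ for all $\lambda\in\F_p$. Since $t+1<p$, this gives $\eta^t\eta'=0$, so $\eta'$ lies in the ideal $(L)$. It follows that, in a basis of $V$ extending a basis $\ell_a$ of $L$, every monomial of $\mu'$ has at least two factors from $L$. Thus $\mu'=\sum_{a<b}\ell_a\ell_bw_{ab}$ with $w_{ab}\in V$, and $\mu'\in\Lambda^3X$ for a subspace $X$ with
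\[
\dim X\leq2d+\binom{2d}2=d(2d+1)\leq4p-3.
\]

If $v$ annihilates $X$, then $\iota_v\mu=x(v)\omega-x\,\iota_v\omega$, and so $x\,\iota_v\omega\in J$. The forms $\iota_v\omega$ obtained in this way make up a subspace $W_0$ of codimension at most $4p-3$ in the support of $\omega$. Modulo $(W_0)$, the form $\omega$ has genus at most $2p-2$. By Lemma~\ref{smallgenus}, $\gamma_p(\omega)\in(\omega)+(W_0)$. Hence $x\gamma_p(\omega)\in J$, and \eqref{reduced} gives $\xi\in J$, a contradiction.
\end{proof}

\section{Constructing and Shrinking the Examples}\label{examples}

By a theorem of Sullivan \cite{sullivan}, every integral three-form is the triple cup product form of a closed oriented three-manifold. The reduction of $\Theta$ modulo $p$ depends only on the reduction of $\mu$. So it is enough to find $\mu$ over $\F_p$, in few variables, with $\dim H(\Lambda,\Theta)<\dim H(\Lambda,\mu)$.

Let $W$ have dimension $4p-2$, and let $\omega\in\Lambda^2W$ have genus $2p-1$. Then
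\begin{equation}\label{notin}
\gamma_p(\omega)\notin(\omega),
\end{equation}
because $\gamma_{p-1}(\omega)$ kills $\omega$, while $\gamma_{p-1}(\omega)\gamma_p(\omega)=\binom{2p-1}{p}\gamma_{2p-1}(\omega)\neq0$. Let $\E$ be an exterior algebra on $W$ and some auxiliary variables. It is a free left $\Lambda^*W$-module on the monomials in the auxiliary variables.

\begin{lemma}\label{criterion}
Let $q_1,\ldots,q_m\in\E$ be two-forms. Suppose there are a homogeneous element $z_0\in\E$ and a left $\Lambda^*W$-linear map $\phi:\E\to\Lambda^*W/(\omega)$ such that
\begin{enumerate}
\item[(i)] $\omega z_0\in(q_1,\ldots,q_m)$,
\item[(ii)] $\phi(z_0)=1$, and
\item[(iii)] $\phi$ vanishes on the ideal generated by all $q_j$ and $\gamma_p(q_j)$.
\end{enumerate}
Adjoin new variables $y_0,\ldots,y_m$ to $\E$ and put $\mu=y_0\omega+\sum_{j\geq1}y_jq_j$. Then $\dim H(\Lambda,\Theta)<\dim H(\Lambda,\mu)$.
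\end{lemma}

\begin{proof}
Put $q_0=\omega$. By (i), there are $z_j\in\E$ of the same degree as $z_0$ with $\sum_{j\geq0}q_jz_j=0$. Let $y=y_0\cdots y_m$, let $\hat y_j=\partial_{y_j}y$, and put $Z=\sum\hat y_jz_j$. Then $\mu Z=y\sum q_jz_j=0$.

If $e_i$ is a variable of $\E$, then $\gamma_p(\mu_i)$ has degree $p\geq2$ in the $y_j$, so it kills $Z$. Hence
\[
\xi Z=y\sum_{j\geq0}\gamma_p(q_j)z_j.
\]
If this were a multiple of $\mu$, then $\sum\gamma_p(q_j)z_j$ would lie in $(q_0,\ldots,q_m)$. Applying $\phi$ would then contradict \eqref{notin}. So $\xi Z\notin\mu\Lambda$.

By Proposition~\ref{normal}, we may replace $\Theta$ by some $\Theta'\in\mu+\xi+\m^{2p+3}$. The lowest-degree terms of elements of $\Theta'\Lambda$ span a space of the same dimension as $\Theta'\Lambda$. This space contains $\mu\Lambda$, and it contains $\xi Z$, the lowest-degree term of $\Theta'Z$. Thus multiplication by $\Theta'$ has larger rank than multiplication by $\mu$, and its homology is smaller.
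\end{proof}

We start with the simplest way to satisfy these conditions.

\begin{example}\label{warmup}
Write $\omega=\sum_{s=1}^{2p-1}a_sb_s$. Take auxiliary variables $f,v,g_1,\ldots,g_{2p-1}$ and the $2p$ forms
\[
vg_s-b_sf,\qquad \sum_sa_sg_s.
\]
Multiplying the last form by $v$ shows that (i) holds for $z_0=f$. Set $\phi(f)=1$ and $\phi(vg_s)=b_s$, and let $\phi$ vanish on all other auxiliary monomials. For (iii), the only products to check are $vg_s-b_sf$ and $v\sum a_sg_s$, which map to $0$ and $-\omega$. This gives a form $\mu$ in $8p$ variables.
\end{example}

This example spends two extra variables on each term of $\omega$. To do better, we arrange the terms of $\omega$ in a rectangular array and spend a bounded number of variables on each row and column. The construction above then produces a matrix of two-forms with trace $\omega$, and further relations pick out the trace.

\begin{proposition}\label{array}
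If $kl\geq2p-1$, then Lemma~\ref{criterion} can be applied so as to give a form $\mu$ in $4p+7+2k+6l$ variables.
\end{proposition}

\begin{proof}
Write $\omega=\sum_{s=1}^k\sum_{t=1}^la_{st}b_{st}$, where $2p-1$ of the pairs $a_{st},b_{st}$ form a basis of $W$ and the rest are zero. Put
\[
\Omega_{tr}=\sum_sa_{st}b_{sr},\qquad\text{so that}\qquad\sum_t\Omega_{tt}=\omega.
\]
Take the $k+3l+6$ auxiliary variables
\[
f_1,\ldots,f_l,\quad g_1,\ldots,g_k,\quad h_1,\ldots,h_l,\quad u_1,\ldots,u_{l+1},\quad v_0,\ldots,v_4,
\]
and set $u_0=u_{l+2}=0$. The $q_j$ are the following $k+3l+2$ forms:
\begin{align*}
A_s&=v_2g_s-\textstyle\sum_tb_{st}f_t &&(1\leq s\leq k),\\
B_t&=v_3h_t-\textstyle\sum_sa_{st}g_s &&(1\leq t\leq l),\\
C&=\textstyle\sum_{t=1}^lh_tu_t-v_1v_4,\\
D_t&=f_tv_0-f_{t+1}v_1 &&(1\leq t\leq l-1),\\
E_t&=u_tv_1-u_{t+1}v_0 &&(0\leq t\leq l+1).
\end{align*}
Including the $y_j$, there are $(4p-2)+(k+3l+6)+(k+3l+3)$ variables, as claimed. Put $z_0=f_1u_1v_1$.

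To check (i), work modulo these forms. For $1\leq r<l$ and $0\leq t\leq l$, the relations $E_t$ and $D_r$ give
\[
f_ru_tv_1\equiv f_ru_{t+1}v_0\equiv f_{r+1}u_{t+1}v_1.
\]
Also $f_ru_0v_1=0$, and $f_ru_{l+1}v_1\equiv0$ by $E_{l+1}$. Moving along diagonals, we find that $f_ru_tv_1\equiv\delta_{rt}z_0$ for $1\leq r,t\leq l$. The relations $B_t$ and $A_s$ give $v_2v_3h_t\equiv-\sum_r\Omega_{tr}f_r$. Hence
\[
0\equiv v_2v_3Cv_1\equiv-\sum_{t,r}\Omega_{tr}f_ru_tv_1\equiv-\omega z_0.
\]

We now define $\phi$. Let $P$ range over the monomials $f_t$, $v_2g_s$ and $v_2v_3h_t$. For $1\leq r\leq l$ put
\[
\pi_r(f_t)=\delta_{rt},\qquad\pi_r(v_2g_s)=b_{sr},\qquad\pi_r(v_2v_3h_t)=-\Omega_{tr},
\]
and put $\pi_0=\pi_{l+1}=0$. For $1\leq r\leq l+1$, set
\begin{gather*}
\phi(Pu_rv_1)=\pi_r(P),\qquad\phi(Pu_rv_0)=\pi_{r-1}(P),\\
\phi(v_2v_3v_1v_4v_0)=\sum_{t=1}^l\pi_{t-1}(v_2v_3h_t).
\end{gather*}
Let $\phi$ vanish on every auxiliary monomial not listed here, up to sign. Then (ii) holds.

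For (iii), we first show that $\phi(q_jN)=0$ for each auxiliary monomial $N$. We need only consider those $N$ for which a listed monomial occurs in $q_jN$. They are as follows, where $i\in\{0,1\}$ and $r'=r-1+i$.
\begin{itemize}
\item For $A_s$, we have $N=u_rv_i$. The value is $\pi_{r'}(v_2g_s)-\sum_tb_{st}\pi_{r'}(f_t)=0$.
\item For $B_t$, we have $N=v_2u_rv_i$. The value is $\pi_{r'}(v_2v_3h_t)+\sum_sa_{st}\pi_{r'}(v_2g_s)=0$.
\item For $C$, we have $N=v_2v_3v_i$. If $i=1$, the value is $-\sum_t\Omega_{tt}=-\omega$, which is zero in $\Lambda^*W/(\omega)$. If $i=0$, it is zero by the choice of $\phi(v_2v_3v_1v_4v_0)$.
\item For $D_t$, we have $N=u_r$. The value is $\pi_r(f_{t+1})-\pi_{r-1}(f_t)=0$.
\item For $E_t$, we have $N=P$. The value is $\pi_t(P)-\pi_t(P)=0$.
\end{itemize}
Finally, $\gamma_p(q_j)$ is a sum of products of at least two distinct terms of $q_j$. Each such product contains two of the variables $f_t,g_s,h_t$, or two of the $u_t$, or both some $h_t$ and $v_4$. No listed monomial does, so $\phi$ vanishes on all multiples of $\gamma_p(q_j)$.
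\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Take $k=\lceil\sqrt{6p}\,\rceil$ and $l=\lceil\sqrt{2p/3}\,\rceil$ in Proposition~\ref{array}. Then $kl\geq2p$ and $2k+6l\leq4\sqrt{6p}+8$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{invert}]
A prime $p>N$ satisfies $b_1(Y)\leq4p-2$. So in each parity the finitely generated groups $H(\Lambda,\Theta)$ and $H(\Lambda,\mu)$, taken over $\Z$, have the same rank and the same $p$-torsion for all $p>N$. They therefore agree after $N!$ is inverted. On the other hand, fix $c>4$. For large $p$, the manifold of Theorem~\ref{main}(3) has $(b_1(Y)+1)/c<p$, and by the universal coefficient theorem \eqref{iso} fails for it over every subring of $\Z_{(p)}$.
\end{proof}

\section{The Mod 2 Calculation}

\begin{proof}[Proof of Theorem~\ref{modtwo}]
The failure at $b_1=16$ is Example~\ref{warmup}. Now let $n\leq10$ and work over $\F_2$. Every basis of $\F_2^n$ lifts to $\Z^n$, so we may choose bases freely.

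Suppose first that $\mu$ is divisible by a linear form. In a suitable basis, $\mu=e_1\sum a_kb_k$, and then $\Theta=e_1\big(\prod(1+a_kb_k)-1\big)$. The automorphism $a_k\mapsto a_k\prod_{j<k}(1+a_jb_j)$ takes $\mu$ to $\Theta$. So we may assume that $\mu$ has no linear factor. Multiplication by $\mu$ is then injective on $\Lambda^0$ and $\Lambda^1$.

Filter $(\Lambda,\Theta)$ by degree. The resulting spectral sequence has $E_4=H(\Lambda,\mu)$, and we must show that the differentials $d_r:E_r^j\to E_r^{j+r}$ vanish for odd $r\geq5$. The pairing into $\Lambda^n$ makes the filtered complex self-dual, so this differential is dual to the one leaving $E_r^{n-j-r}$. As $n\leq10$, one of $j$ and $n-j-r$ is at most $2$. It is therefore enough to show that each nonzero $z\in\Lambda^2$ with $\mu z=0$ is the lowest-degree term of a cocycle for $\Theta$. By Proposition~\ref{closed}, this means that $z\in H^2(\torus;\F_2)$ lifts to the mod 2 cohomology of \eqref{twisted}. That condition does not depend on the basis, so we may assume that $z$ is in standard form. Let $g$ be its genus and $X$ its support.

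If $g=1$, then $\mu\in(X)$. Hence $\Theta\in(X)$ and $\Theta z=0$.

If $g=2$, then $z$ is injective on $\Lambda^{\leq1}X$, so $\mu\in(X)^2$. Hence $\Theta-\mu\in(X)^3$ and $\Theta z\in(X)^5=0$.

If $g=3$, then Lemma~\ref{lefschetz}, applied to $\Lambda^{\leq2}X$, shows that $\mu\in Vz+\Lambda^3X$. So we may assume that $z$, $\mu$ and $\Theta$ involve only seven variables. Then $\Theta z$ is a multiple of their product. Since $\mu\neq0$, we can write $\Theta z=\mu z'$ with $z'$ of degree $4$ in these variables. Now $\Theta z'=\mu z'$, so $z+z'$ is a cocycle.

If $g\geq4$, then Lemma~\ref{lefschetz} gives $\mu\in Vz$, which we have excluded.
\end{proof}

\end{document}
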